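\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{examples}[thm]{Examples}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\En}{\mathcal E}
\numberwithin{equation}{section}

\title{Theta Functions of Packings and 2D Crystallization\\ for Long-Range Attractive Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, among all planar sets with minimal distance at least $1$, the triangular lattice maximizes the sum of Gaussians, at every point and for every width. Consequently, hard disks with an arbitrary summable completely monotonic attraction crystallize on the triangular lattice. This covers the attractions $-r^{-m}$ for all $m>2$ and the Yukawa attractions of any range, and the competitors are arbitrary configurations. The proof folds a packing onto the lattice so as to produce a supersolution of the heat equation. It also applies to the regular triangular tilings of the sphere and of the hyperbolic plane. Furthermore, we prove crystallization among all configurations for the Lennard-Jones type potentials $a_2r^{-n}-a_1r^{-m}$, for every $m\in(2,n)$, as soon as $n$ exceeds an absolute constant.
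\end{abstract}

\tableofcontents

\section{Introduction and statement of the main results}

A solid holds together without external pressure because its atoms repel each other at short distance and attract each other further away. According to the crystallization conjecture (see \cite{BL}), the configurations of least energy for the usual models of these two effects become periodic when the number of particles grows. In the plane, the expected structure is a dilate of the triangular lattice
$$\Lambda=\Z(1,0)\oplus\Z(1/2,\sqrt3/2).$$
Classical models, written as functions of the distance $r$, include:
\begin{itemize}
\item the Sutherland potential, a hard core followed by the attraction $-r^{-m}$, where $m=6$ corresponds to van der Waals forces;
\item the hard-core Yukawa potential, with attraction $-e^{-br}/r$, used for colloids;
\item the Lennard-Jones type potentials $a_2r^{-n}-a_1r^{-m}$.
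\end{itemize}

Crystallization among all planar configurations was proved by Heitmann and Radin \cite{HR} for sticky disks, by Radin \cite{Rad} for soft disks, by Theil \cite{Theil} for a class of narrow wells, and by E and Li \cite{ELi} in the presence of a three-body term. In these works the interaction beyond nearest neighbours is absent or is a small perturbation. For instance, Theil assumes $|V''(r)|\le\epsilon r^{-7}$ for $r\geq4/3$, with $\epsilon$ small.

Long-range potentials are better understood if only Bravais lattices $L$ compete. We write $L^*=L\setminus\{0\}$ and
$$\theta_L(\alpha)=\sum_{p\in L}e^{-2\pi\alpha\|p\|^2},\qquad E_f[L]=\sum_{p\in L^*}f(\|p\|^2),\qquad \zeta_L(s)=\sum_{p\in L^*}\|p\|^{-s}.$$
Montgomery \cite{Mont} showed that the triangular lattice minimizes $\theta_L(\alpha)$ at fixed density. B\'etermin \cite{Bet} deduced its minimality among lattices, without density constraint, for some attractive-repulsive potentials, and proposed this as a first step towards the ground state among all configurations. Further Lennard-Jones exponents are treated, still among lattices, in \cite{Bet23}. Cohn and Kumar \cite{CK} conjectured that Montgomery's theorem holds among all configurations of given density. The analogous statement in dimensions $8$ and $24$ is proved in \cite{CKMRV}, and a proof in the plane is given in the recent preprint \cite{OAI}.

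These universal optimality theorems bound Gaussian sums from below, and so they concern repulsion. Attraction requires a sharp bound from above. Our first theorem gives such a bound, and it holds for each particle separately. A \emph{packing} is a set $X\subset\R^2$ whose points are at mutual distance at least $1$. A \emph{copy} of a set is its image by an isometry.

\begin{thm}\label{THM1}
For any packing $X$, any $z\in\R^2$ and any $\alpha>0$,
\begin{equation}\label{main}
\sum_{q\in X}e^{-2\pi\alpha\|z-q\|^2}\le\theta_\Lambda(\alpha),
\end{equation}
with equality if and only if $X$ is a copy of $\Lambda$ containing $z$. Moreover, if $f\not\equiv0$ is completely monotonic and $E_f[\Lambda]<+\infty$, then for any $p\in X$
\begin{equation}\label{mainCM}
\sum_{q\in X\setminus\{p\}}f(\|p-q\|^2)\le E_f[\Lambda],
\end{equation}
with equality if and only if $X$ is a copy of $\Lambda$.
\end{thm}

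The closest earlier statement that we know is B\'etermin's maximality of $\Lambda$ among Bravais lattices with prescribed bonds \cite{Bet21}. In the limit $\alpha\to0$, inequality \eqref{main} gives Thue's theorem on the density of disk packings.

For a potential $V$ and a finite set $X$, let $\En_V[X]=\frac12\sum_{p\ne q\in X}V(\|p-q\|)$.

\begin{defi}
Let $\ell>0$. A point $p\in X$ is \emph{$(L,\epsilon)$-crystalline} if there is a copy $\Lambda'$ of $\ell\Lambda$ through $p$ such that each point of $X\cap B(p,L)$ is within $\epsilon$ of $\Lambda'$, and each point of $\Lambda'\cap B(p,L)$ is within $\epsilon$ of exactly one point of $X$. We say that $V$ \emph{crystallizes on $\ell\Lambda$} if, with $e=\frac12\sum_{\lambda\in\Lambda^*}V(\ell\|\lambda\|)$:
\begin{enumerate}
\item[(C1)] $\En_V[X]\ge e\,\sharp X$ for every finite $X\subset\R^2$;
\item[(C2)] if $\sharp X_N=N\to\infty$ and $\En_V[X_N]\le eN+o(N)$, then for any $L>0$ and $\epsilon\in(0,\ell/4)$ all but $o(N)$ points of $X_N$ are $(L,\epsilon)$-crystalline.
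\end{enumerate}
\end{defi}

Large pieces of $\ell\Lambda$ have energy $eN+o(N)$. Hence $e$ is then the ground state energy per particle, and (C2) applies to minimizers. Applying (C2) to large pieces of a periodic set shows also that $\ell\Lambda$ is, up to isometry, the only minimizer of the energy per particle among periodic configurations of all densities.

\begin{thm}\label{THM2}
We have the following two cases.

\smallskip\noindent\textnormal{\textbf{A. Hard disks with attraction.}} Let $f$ be as in Theorem \ref{THM1}. The potential given by $V(r)=+\infty$ for $r<1$ and $V(r)=-f(r^2)$ for $r\ge1$ crystallizes on $\Lambda$.

\smallskip\noindent\textnormal{\textbf{B. Lennard-Jones type potentials.}} There is an absolute constant $n_0$ such that, for any $n\ge n_0$, any $m\in(2,n)$ and any $a_1,a_2>0$, the potential $V(r)=a_2r^{-n}-a_1r^{-m}$ crystallizes on $\ell\Lambda$, where
$$\ell=\left(\frac{a_2\,n\,\zeta_\Lambda(n)}{a_1\,m\,\zeta_\Lambda(m)}\right)^{\frac1{n-m}}.$$
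\end{thm}

The condition $m>2$ is needed for the energy per particle to be finite. When $m$ is close to $2$, nearest neighbours carry an arbitrarily small part of the attraction. We do not compute $n_0$, so part B makes no claim about the pair $(n,m)=(12,6)$.

The proof of Theorem \ref{THM1} needs neither linear programming bounds nor numerical computation, and it extends to constant curvature. Let $\M$ be the unit sphere if $k\in\{3,4,5\}$ and the hyperbolic plane if $k\ge7$. Let $\Lambda_k\subset\M$ be the vertex set of the tiling by equilateral triangles with $k$ triangles at each vertex, $\ell_k$ its edge length, $O\in\Lambda_k$, and $h_t$ the heat kernel of $\M$.

\begin{thm}\label{THM3}
If the points of $X\subset\M$ are at mutual distance at least $\ell_k$, then for any $p\in X$ and $t>0$,
$$\sum_{q\in X}h_t(p,q)\le\sum_{\lambda\in\Lambda_k}h_t(O,\lambda),$$
with equality if and only if $X$ is a copy of $\Lambda_k$.
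\end{thm}

Section 2 contains preliminaries, including a classical dissection of Voronoi cells. Theorem \ref{THM1} is proved in Section 3, where we also comment on the method. Parts A and B of Theorem \ref{THM2} are proved in Sections 4 and 5, and Theorem \ref{THM3} in Section 6.

\section{Preliminaries}

\subsection{Theta functions and heat kernel}

Let $h_t(z)=(4\pi t)^{-1}e^{-\|z\|^2/4t}$. For a packing $X$ we set
$$u_X(t,z)=\sum_{q\in X}h_t(z-q),\qquad u=u_\Lambda .$$
These functions solve the heat equation. With $\alpha=1/(8\pi t)$, inequality \eqref{main} reads $u_X(t,z)\le u(t,0)$. By the Poisson formula, all the Fourier coefficients of the $\Lambda$-periodic function $u(t,\cdot)$ are positive. Hence
\begin{equation}\label{max}
u(t,z)<u(t,0)\quad\text{for } z\notin\Lambda .
\end{equation}

We use the points
$$O=(0,0),\qquad O'=(1,0),\qquad P=\left(\tfrac12,0\right),\qquad Q=\left(\tfrac12,\tfrac1{2\sqrt3}\right),$$
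and we set $R=\|Q\|=1/\sqrt3$. Let $T$ and $T'$ be the closed triangles $OPQ$ and $O'PQ$. The reflections in the three sides of $T$ preserve $\Lambda$, and the images of $T$ under the group that they generate tile the plane.

For $z=(x_z,y_z)$, let
$$D_z=(x-x_z)\partial_y-(y-y_z)\partial_x$$
be the counterclockwise infinitesimal rotation about $z$. It is affine in $z$ and commutes with the Laplacian. If a reflection $\sigma$ preserves $\Lambda$, then
\begin{equation}\label{refl}
(D_zu)\circ\sigma=-D_{\sigma z}u .
\end{equation}
In particular, $D_zu$ vanishes on every mirror line of $\Lambda$ through $z$.

\subsection{Completely monotonic functions}

A smooth function $f$ on $(0,+\infty)$ is \emph{completely monotonic} if $(-1)^jf^{(j)}\ge0$ for all $j\ge0$. By the Hausdorff--Bernstein--Widder theorem, this is equivalent to
\begin{equation}\label{Bern}
f(r)=\int_{[0,+\infty)}e^{-rs}\,d\mu_f(s)
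\end{equation}
for a nonnegative measure $\mu_f$. If $E_f[\Lambda]<+\infty$, then $\mu_f(\{0\})=0$ and $\int_1^\infty f(r^2)r\,dr<+\infty$. As $f$ is nonincreasing, the sum of $f(\|q\|^2)$ over the points of a packing outside $B(0,L)$ then tends to $0$ as $L\to\infty$, uniformly in the packing.

\begin{examples}
The interactions $f(r^2)=r^{-m}$ with $m>2$, and $e^{-br}/r$, $K_0(br)$, $e^{-br}$, $e^{-br^2}$ with $b>0$, are of this kind. So are their positive combinations.
\end{examples}

\subsection{Dissection of truncated Voronoi cells}

The following dissection comes from the classical proofs of Thue's theorem (see \cite{FT,Rog}). Let $X$ be a packing. For $p\in X$, let $K_p$ be the intersection of the Voronoi cell of $p$ with the closed disk $\overline B(p,R)$. The sets $K_p$ have disjoint interiors, contain $B(p,1/2)$, and their union is $\bigcup_p\overline B(p,R)$.

If $q\in X$ and $0<\|p-q\|<2R$, the circles of radius $R$ about $p$ and $q$ meet at two points. The diagonals of the rhombus formed by these two points, $p$ and $q$ cut it into four right triangles with hypotenuse $R$. Their angle at $p$ or $q$ is
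$$\vartheta=\arccos\frac{\|p-q\|}{2R}\in\left(0,\frac\pi6\right].$$

\begin{lemma}\label{dissect}
The set $K_p$ is the union, with disjoint interiors, of those of these right triangles which have $p$ as a vertex, and of circular sectors of radius $R$ centered at $p$. The number of pieces is bounded by an absolute constant.
\end{lemma}
\begin{proof}
We obtain $K_p$ by removing from $\overline B(p,R)$ one cap for each $q$ with $0<\|p-q\|<2R$. This cap lies in the sector over the open arc $\partial B(p,R)\cap B(q,R)$, so it suffices to show that these arcs are disjoint. Suppose that $z$ belongs to the arcs of $q$ and $q'$. Two of the points $p,q,q'$ are seen from $z$ under an angle at most $2\pi/3$. Their distances $r_1,r_2$ to $z$ are at most $R$, and are not both equal to $R$. Their squared mutual distance is then at most $r_1^2+r_2^2+r_1r_2<3R^2=1$, a contradiction.
\end{proof}

\section{Theta functions of packings and optimality of $\Lambda$}

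\subsection{Variations of $u$}

We set $g_O=-D_Ou$, $g_P=D_Pu$ and $g_Q=-D_Qu$. These functions solve the heat equation.

\begin{lemma}\label{mono}
For any $t>0$, the functions $g_O,g_P,g_Q$ are nonnegative on $T$.
\end{lemma}
\begin{proof}
\textbf{STEP 1: Small times.} As $t\to0$, $\nabla(u-h_t)\to0$ uniformly on $T$. Moreover $D_zh_t=\frac{h_t}{2t}(x_zy-y_zx)$, so that $D_Oh_t=0$, $D_Ph_t\ge0$ and $D_Qh_t\le0$ on $T$. Thus the negative parts of $g_O,g_P,g_Q$ tend to $0$ uniformly on $T$.

\smallskip\noindent\textbf{STEP 2: Derivatives along the sides.} Let
$$\tau_1=g_P+g_Q=-\frac{\partial_xu}{2\sqrt3},\qquad \tau_2=g_P+g_O=-\frac{\partial_yu}2,\qquad \tau_3=g_P+\frac14g_O+\frac34g_Q=-\frac{\sqrt3\,\partial_xu+\partial_yu}8 .$$
They solve the heat equation, and they are even with respect to the lines $OP$, $PQ$ and $OQ$ respectively. By \eqref{refl}, they vanish at the vertices of $T$, and
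\begin{equation}\label{sides}
(\tau_1,\tau_2,\tau_3)=
\begin{cases}
(g_Q,\,0,\,\frac34g_Q)&\text{on }OP,\\
(0,\,g_O,\,\frac14g_O)&\text{on }PQ,\\
(g_P,\,g_P,\,g_P)&\text{on }OQ.
\end{cases}
\end{equation}
Let $\tau=\min(\tau_1,\tau_2,\tau_3)$. By \eqref{sides}, if $\tau<0$ at a point of a side, then at this point $\tau$ equals the $\tau_i$ which is even with respect to that side.

Suppose that $\tau(t_1,\cdot)$ takes a negative value on $T$. By Step 1, for small $\epsilon>0$ the function $\tau+\epsilon t$ attains a negative minimum on $(0,t_1]\times T$, at a point $(t_0,z_0)$. The point $z_0$ is not a vertex. Choose $i$ with $\tau_i(t_0,z_0)=\tau(t_0,z_0)$, taking the even function if $z_0$ lies on a side. Then $z_0$ is a local minimum of $\tau_i(t_0,\cdot)$ in $\R^2$. Hence $\Delta\tau_i\ge0$ and $\partial_t\tau_i\le-\epsilon$ at $(t_0,z_0)$, which contradicts the heat equation. Therefore $\tau\ge0$ on $T$.

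\smallskip\noindent\textbf{STEP 3: Conclusion.} Each of $g_O,g_P,g_Q$ vanishes on two sides of $T$, and it is nonnegative on the third one by \eqref{sides} and Step 2. We conclude by Step 1 and the maximum principle.
\end{proof}

\begin{corollary}\label{signs}
For any $t>0$:
\begin{enumerate}
\item $D_Ou\le0$ on $T\cup T'$, and $D_Qu\ge0$ on $T'$;
\item $D_O^2u\ge0$ on the segment $OQ$;
\item $\nabla u(t,Q)=0$ and $\partial_tu(t,Q)\ge0$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $\sigma$ be the reflection in $PQ$. As $\sigma O=2P-O$, \eqref{refl} gives $g_O\circ\sigma=g_O+2g_P$ and $g_Q\circ\sigma=-g_Q$. This proves 1. Point 2 follows because $D_Ou$ is nonpositive on $T$ and vanishes on $OQ$.

Since $g_O\geq0$, the value of $u$ at a point of $T$ is at least its value at the point of $OQ$ with the same norm. Since $\tau_3\ge0$, $u$ is nonincreasing from $O$ to $Q$. Thus $Q$ is a global minimum of $u(t,\cdot)$, and $\partial_tu=\Delta u\ge0$ there.
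\end{proof}

\subsection{Folding and comparison: Proof of Theorem \ref{THM1}}\label{fold}

\begin{proof}
We may assume $X\ne\emptyset$.

\smallskip\noindent\textbf{STEP 1: The folding map.} We define $\xi:\R^2\to\R^2$ on the pieces given by Lemma \ref{dissect}.
\begin{itemize}
\item On a right triangle of $K_p$, $\xi$ is the isometry which sends $p$ to $O$, the hypotenuse to $OQ$, and the triangle to the side of $OQ$ containing $P$.
\item On a sector of $K_p$, $\xi(z)$ is the point of the segment $OQ$ with norm $\|z-p\|$.
\item Outside $\bigcup_pK_p$, $\xi=Q$.
\end{itemize}
These definitions agree on common boundaries. Indeed, hypotenuses and radii are mapped isometrically onto $OQ$, the four triangles of a rhombus are mirror images of one another, and all points at distance $R$ from $X$ are sent to $Q$. Hence $\xi$ is Lipschitz. Note that $\|\xi(z)\|=\|z-p\|$ on $K_p$.

A triangle with angle $\vartheta$ at $p$ is mapped onto a triangle $OFQ$ with right angle at $F$. Its angle at $O$ is $\vartheta\le\pi/6$, and its angle at $Q$ is $\pi/2-\vartheta\in[\pi/3,\pi/2)$. So $F$ lies in the angle $QOO'$ and in the angle $PQO'$, that is, $F\in T'$. It follows that
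\begin{equation}\label{legs}
[O,F]\subset T\cup T',\qquad [Q,F]\subset T'.
\end{equation}

\smallskip\noindent\textbf{STEP 2: A supersolution.} Let $w(t,z)=u(t,\xi(z))$. We claim that on each piece $S$, with outward normal $\mathbf n$,
\begin{equation}\label{super}
\partial_tw-\Delta w\ge0\ \text{ in }S,\qquad \partial_{\mathbf n}w\ge0\ \text{ on }\partial S .
\end{equation}

On a triangle, identified with $OFQ$, $w$ solves the heat equation. Its outward normal derivative is $0$ on $OQ$. It equals $-D_Ou/\|z\|$ on $OF$ and $D_Qu/\|z-Q\|$ on $QF$. Both are nonnegative by \eqref{legs} and Corollary \ref{signs}.1.

On a sector, $w$ is a function of $r=\|z-p\|$. The heat equation for $u$ in polar coordinates gives $\partial_tw-\Delta w=r^{-2}(D_O^2u)\circ\xi$, which is nonnegative by Corollary \ref{signs}.2. The normal derivative vanishes on the radii, and also on the arc because $\nabla u(t,Q)=0$.

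Outside $\bigcup_pK_p$ we have $\nabla w=0$ and $\partial_tw\ge0$, by Corollary \ref{signs}.3.

\smallskip\noindent\textbf{STEP 3: Comparison.} Fix $(t,z)$. For $0<s<t$ let $\chi=h_{t-s}(z-\cdot)$ and $I(s)=\int_{\R^2}\chi\,w(s,\cdot)$. Locally uniformly in $s$, the derivatives of $w$ on the pieces are bounded, and $\chi$ has Gaussian decay. Green's formula on each piece and \eqref{super} give
\begin{equation}\label{Iprime}
I'(s)=\int_{\R^2}\big(\chi\,\partial_sw+\nabla\chi\cdot\nabla w\big)=\sum_S\left(\int_S\chi\,(\partial_sw-\Delta w)+\int_{\partial S}\chi\,\partial_{\mathbf n}w\right)\ge0 .
\end{equation}
As $s\to t$, $I(s)\to w(t,z)$. Moreover $w\ge0$, and $w(s,\cdot)\ge h_s(\cdot-p)$ on $B(p,1/2)$ for each $p\in X$. Hence $\liminf_{s\to0}I(s)\ge u_X(t,z)$. With \eqref{max}, we obtain
\begin{equation}\label{compare}
u_X(t,z)\le u(t,\xi(z))\le u(t,O),
\end{equation}
which proves \eqref{main}.

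\smallskip\noindent\textbf{STEP 4: The equality case.} Suppose $u_X(t,z)=u(t,O)$. Then $I$ is constant and all the terms in \eqref{Iprime} vanish. So $w$ is a distributional solution of the heat equation on $(0,t)\times\R^2$, and $w(s,\cdot)$ is real analytic for $s<t$. As it is not constant, it is not constant on any open set. Thus the closed disks $\overline B(p,R)$ cover the plane.

In particular two of these disks overlap, and there is a triangular piece. On it we have $w=u\circ\iota$ for an isometry $\iota$, and by analyticity this holds everywhere. The set of points where $w(s,\cdot)\to+\infty$ as $s\to0$ is $X$ by construction, and it is also $\iota^{-1}(\Lambda)$. Hence $X$ is a copy of $\Lambda$, and $z\in X$ by \eqref{max}. The converse is clear.

Finally, take $z=p\in X$ in \eqref{main}, subtract $1$ from both sides, and integrate as in \eqref{Bern}. This gives \eqref{mainCM} and its equality case.
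\end{proof}

\subsection{Remarks about the method}

\begin{remark}
Gluing copies of an extremal solution into a comparison function goes back to Ahlfors' work on the Bloch and Landau constants \cite{Ahl}. Rotations of angular sectors are used in Dubinin's dissymmetrization; see also \cite{BS} for related comparison results. Lemma \ref{mono} is of the same nature as the monotonicity of Neumann solutions in triangles, studied in connection with the hot spots conjecture \cite{BB}. What makes these ideas work here is that the packing condition $\vartheta\le\pi/6$ gives the favourable sign on both legs of every triangle.
\end{remark}

\begin{remark}
Monotonicity of $f$ would not be sufficient. If $f$ is the indicator function of $(0,2]$, then $E_f[\Z^2]=8$ and $E_f[\Lambda]=6$. See \cite{BDP} for crystallization on the square lattice with wide wells.
\end{remark}

\section{Hard disks with attraction: Proof of Theorem \ref{THM2}.A}

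\begin{proof}
Only packings have finite energy, and (C1) follows by summing \eqref{mainCM} over $p$.

The packings containing $0$ form a compact set for local convergence. The function $X\mapsto\sum_{q\in X\setminus\{0\}}f(\|q\|^2)$ is continuous on it, by the uniform tail bound of Section 2.2. By Theorem \ref{THM1}, every maximizing sequence therefore has a subsequence converging to a copy of $\Lambda$. Hence, given $L$ and $\epsilon$, there is $\gamma>0$ such that the left-hand side of \eqref{mainCM} is at most $E_f[\Lambda]-\gamma$ whenever $p$ is not $(L,\epsilon)$-crystalline. A finite packing $X$ has at most $2(\En_V[X]-e\,\sharp X)/\gamma$ such points, which proves (C2).
\end{proof}

\begin{remark}
As \eqref{mainCM} holds for each particle, the same proof applies to hard disks with a many-body energy of embedded-atom type $\sum_pU\big(\sum_{q\ne p}f(\|p-q\|^2)\big)$, where $U$ is any continuous and strictly decreasing function on $[0,+\infty)$.
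\end{remark}

\section{Lennard-Jones type potentials}

\subsection{Definitions and a stability inequality}

We write $\zeta=\zeta_\Lambda$. After dividing lengths by $\ell$ and multiplying the energy by a constant, we have
$$V(r)=\frac{r^{-n}}{n\zeta(n)}-\frac{r^{-m}}{m\zeta(m)},\qquad \ell=1,\qquad 2e=\frac1n-\frac1m<0 .$$
In this section $X$ is finite, $N=\sharp X$, $r_{pq}=\|p-q\|$, $\delta_{pq}=r_{pq}-1$ and $S_p=\sum_{q\ne p}V(r_{pq})$.

Suppose that $X$ has minimal distance at least $0.99$. A pair with $r_{pq}\le1.1$ is called a \emph{bond}, and we write $p\sim q$. Two bonds at $p$ make an angle at least $2\arcsin(0.45)>2\pi/7$. Hence the number $\deg p$ of bonds at $p$ is at most $6$. We define the dilation and the distortion at $p$ by
$$s_p=\sum_{q\sim p}\delta_{pq},\qquad d_p=6-\deg p+\sum_{q\sim p}\delta_{pq}^2\in[0,6].$$

\begin{prop}\label{stab}
There is $n_0$ with the following property. Let $n\ge n_0$ and $2<m<n$. If $S_p\le0$ for all $p\in X$, then $X$ has minimal distance at least $0.99$, and
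$$\sum_pS_p\ge2eN+c\sum_pd_p,$$
where $c>0$ depends only on $n$ and $m$.
\end{prop}

The next four subsections are devoted to its proof.

\subsection{Rapidly decaying tails}

The following lemma is in the spirit of the resummation of long bonds in \cite{Theil}. For $W\in C^2([1.1,+\infty))$ we set
$$\|W\|_*=\sup_{r\ge1.1}r^{16}\big(|W|+|W'|+|W''|\big),\qquad W_0=\sum_{\|\lambda\|>1}W(\|\lambda\|),\qquad W_1=\frac16\sum_{\|\lambda\|>1}\|\lambda\|W'(\|\lambda\|),$$
where $\lambda$ runs over $\Lambda$.

\begin{lemma}\label{tail}
There is an absolute constant $C$ such that, if $X$ has minimal distance at least $0.99$,
$$\Big|\sum_p\sum_{q:\,r_{pq}>1.1}W(r_{pq})-NW_0-W_1\sum_ps_p\Big|\le C\|W\|_*\sum_pd_p .$$
\end{lemma}
\begin{proof}
By a smooth partition of unity, it suffices to prove the bound $CL^{14}\sum_pd_p$ when $W$ has $C^2$ norm at most $1$ and vanishes beyond an integer $L\ge2$. Let $\mathcal D_p=\sum_{\|q-p\|\le10L}d_q$. We call $p$ \emph{good} if $\mathcal D_p\le c_0L^{-4}$, where $c_0$ is a small absolute constant. Since $\sum_p\mathcal D_p\le CL^2\sum_pd_p$, there are at most $CL^6\sum_pd_p$ bad points.

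\smallskip\noindent\textbf{STEP 1: Charts.} Let $p$ be good. We claim that there are a rotation $\omega$ and an injection $Y_p:\Lambda\cap B(0,8L)\to X$, whose image contains $X\cap B(p,7L)$, such that $Y_p(0)=p$ and
\begin{equation}\label{chart}
\|Y_p(\lambda)-p-\omega\lambda\|\le CL^2\sqrt{\mathcal D_p}\le0.01 .
\end{equation}

Each $q\in X\cap B(p,9L)$ has six bonds of nearly unit length. The angles between consecutive ones exceed $59.3^\circ$, so they are less than $63.5^\circ$. Hence consecutive neighbours of $q$ are bonded, and all twelve bonds have length $1+O(\sqrt{\mathcal D_p})$. The neighbours of $q$ are therefore within $C\sqrt{\mathcal D_p}$ of the vertices of a regular unit hexagon centered at $q$. The orientations of the hexagons of two bonded points differ by $O(\sqrt{\mathcal D_p})$ modulo $\pi/3$.

From $q\ne p$, a step along the bond pointing most nearly to $p$ decreases the distance to $p$ by at least $0.3$. So $q$ is joined to $p$ by $O(L)$ bonds inside the ball. Let $\omega$ be the orientation at $p$. All the bond vectors at points of the ball are within $CL\sqrt{\mathcal D_p}$ of minimal vectors of $\omega\Lambda$, and thus $q$ is within $CL^2\sqrt{\mathcal D_p}$ of $p+\omega\Lambda$. Distinct points of $X$ are close to distinct lattice sites. If a site in $B(p,8L)$ is occupied, so are its six neighbours. The claim follows.

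\smallskip\noindent\textbf{STEP 2: Linearization.} Let $\mathcal H$ be the hexagon formed by the points of $\Lambda$ at graph distance at most $2L$ from $0$. For $v:\mathcal H\to\R^2$ and a bond $b=\{\lambda,\lambda'\}\subset\mathcal H$, let $\varepsilon_b(v)=(\lambda-\lambda')\cdot(v(\lambda)-v(\lambda'))$.

Suppose $\max_b|\varepsilon_b(v)|\le1$. Then the piecewise affine interpolation of $v$ has a bounded symmetric gradient, and the skew parts on adjacent triangles differ by $O(1)$. So $v$ is within $CL^2$ of an infinitesimal rigid motion. The linear form
$$\mathcal L(v)=\sum_{\|\lambda\|>1}W'(\|\lambda\|)\frac\lambda{\|\lambda\|}\cdot(v(\lambda)-v(0))$$
vanishes on such motions, whence $|\mathcal L(v)|\le CL^4\max_b|\varepsilon_b(v)|$ for all $v$. By the Hahn--Banach theorem, $\mathcal L=\sum_bc_b\varepsilon_b$ with $\sum_b|c_b|\le CL^4$. By averaging, we may take $(c_b)$ invariant under the twelve symmetries of $\mathcal H$. The choice $v(\lambda)=\lambda$ gives $\sum_bc_b=6W_1$. So the sum of $c_b$ over the bonds parallel to a given bond is $2W_1$.

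For good $p$, Taylor's formula and \eqref{chart} now give
\begin{equation}\label{lin}
\sum_{q:\,r_{pq}>1.1}W(r_{pq})=W_0+\sum_{b\subset\mathcal H}c_b\,\delta_{Y_p(b)}+O(L^8\mathcal D_p).
\end{equation}

\smallskip\noindent\textbf{STEP 3: Summation.} We sum \eqref{lin} over the good points. Let $\beta$ be a bond with an endpoint $p$ such that all points of $X\cap B(p,3L)$ are good. For each such point $p'$, the map $Y_p^{-1}\circ Y_{p'}$ is injective on $\mathcal H$ and preserves bonds, so it is the restriction of a symmetry of $\Lambda$. By invariance of $(c_b)$, the total coefficient of $\delta_\beta$ is the sum of $c_b$ over the translates of $Y_p^{-1}(\beta)$, namely $2W_1$. This is also its coefficient in $W_1\sum_ps_p$.

There are at most $CL^8\sum_pd_p$ other bonds, each with coefficient $O(L^6)$. Each bad point contributes $O(L^2)$, and the remainders in \eqref{lin} add up to $O(L^{10})\sum_pd_p$. This proves the required bound.
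\end{proof}

For $W\in C^2((0,+\infty))$, let $\rho_W(\delta)=W(1+\delta)-W(1)-W'(1)\delta$. Adding the contribution of the bonds to Lemma \ref{tail}, we get
\begin{equation}\label{expand}
\begin{split}
\sum_{p\ne q}W(r_{pq})={}&N\sum_{\lambda\in\Lambda^*}W(\|\lambda\|)+\frac16\sum_{\lambda\in\Lambda^*}\|\lambda\|W'(\|\lambda\|)\sum_ps_p\\
&+\sum_p\Big[\sum_{q\sim p}\rho_W(\delta_{pq})-(6-\deg p)W(1)\Big]+O(\|W\|_*)\sum_pd_p .
\end{split}
\end{equation}

\subsection{Large attractive exponents}

\begin{lemma}\label{large}
There is an absolute constant $m_0$ such that the conclusion of Proposition \ref{stab} holds whenever $n>m\ge m_0$.
\end{lemma}
\begin{proof}
We have $V=\int_m^nV_s\,s^{-2}ds$, where
$$V_s(r)=s^2\frac{\partial}{\partial s}\frac{r^{-s}}{s\zeta(s)}=\frac{-r^{-s}(1+s\log r)+\kappa_sr^{-s}}{\zeta(s)},\qquad \kappa_s=-\frac{s\zeta'(s)}{\zeta(s)}>0 .$$
As $s\to\infty$, we have $\zeta(s)\to6$, $\kappa_s\to0$ and $\|V_s\|_*\to0$.

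Suppose that the minimal distance $\varrho$ of $X$ is less than $0.99$, and that it is attained at $p$. For $s\ge6$ we have $\zeta(s)V_s(r)\ge-2\min(1,r^{-3})$. Hence, for $s$ larger than an absolute constant,
$$\zeta(s)\sum_{q\ne p}V_s(r_{pq})\ge\varrho^{-s}\big(s\log(1/\varrho)-1\big)-C\varrho^{-2}>0 .$$
Integration in $s$ gives $S_p>0$, contrary to the assumption.

We now apply \eqref{expand} to $V_s$. By definition, $\sum_{\Lambda^*}V_s(\|\lambda\|)=-1$ and $\sum_{\Lambda^*}\|\lambda\|V_s'(\|\lambda\|)=0$. Moreover $V_s(1)\to-1/6$. Let $y=s\log(1+\delta)$ with $|\delta|\le0.1$. As $\kappa_sr^{-s}$ is convex,
$$\zeta(s)\rho_{V_s}(\delta)\ge1-e^{-y}(1+y)\ge c\min(y^2,1)\ge c'\delta^2 .$$
Thus $\sum_{p\ne q}V_s(r_{pq})\ge-N+c''\sum_pd_p$ for all large $s$, with $c''>0$ absolute. We conclude by integrating against $s^{-2}ds$.
\end{proof}

\subsection{A local bound for the attraction}

For $m\le m_0$ the attraction cannot be treated as a small tail. We bound it by a sum over Voronoi cells, using Neumann bracketing for Yukawa potentials. In this subsection all constants are uniform in $m\in(2,m_0]$.

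If $\deg p=6$, let $d_p^-$ be the sum of $\min(\delta_{qq'},0)^2$ over the six pairs $\{q,q'\}$ of consecutive neighbours of $p$.

\begin{prop}\label{attr}
There are $C_0>0$ and $\eta_0\in(0,0.01)$ such that, for any $X$ with minimal distance at least $1-\eta_0$,
\begin{equation}\label{attrsum}
\sum_{p\ne q}\frac{r_{pq}^{-m}}{m\zeta(m)}\le\frac Nm+\sum_p\Phi_p,
\end{equation}
where the numbers $\Phi_p$ have the following properties.
\begin{enumerate}
\item If $d_p\le\eta_0^2$, then $\Phi_p\le-s_p/6+C_0(d_p+d_p^-)$.
\item For any $\eta>0$ there are $\epsilon,\gamma>0$, independent of $X$, such that $\Phi_p\le-\gamma$ whenever $d_p>\eta^2$ and $X$ has minimal distance at least $1-\epsilon$.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{STEP 1: Definition of $\Phi_p$.} Let $K_0$ and $I_0$ be the modified Bessel functions. The function $G_\mu(r)=K_0(\mu r)/2\pi$ is the fundamental solution of $-\Delta+\mu^2$, and
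$$r^{-m}=c_m\int_0^\infty G_\mu(r)\mu^{m-1}d\mu,\qquad c_m=\frac{2^{3-m}\pi}{\Gamma(m/2)^2}.$$
Let $\nu_p$ be the uniform probability measure on $\partial B(p,1/4)$. By the mean value formula, $\iint G_\mu\,d\nu_pd\nu_q=I_0(\mu/4)^2G_\mu(r_{pq})$ for $p\ne q$. For a convex set $\Omega$ with $B(p,0.49)\subset\Omega\subset B(p,1)$, we define
$$J_\mu(\Omega)=\sup_{v\in H^1(\Omega)}\left\{2\int v\,d\nu_p-\int_\Omega\big(|\nabla v|^2+\mu^2v^2\big)\right\}.$$
This quantity is nonincreasing in $\Omega$. Let $\Omega_p$ be the Voronoi cell of $p$ intersected with $B(p,1)$, and let $v=G_\mu*\sum_p\nu_p$. Then
$$\sum_{p,q}\iint G_\mu\,d\nu_pd\nu_q=2\sum_p\int v\,d\nu_p-\int_{\R^2}\big(|\nabla v|^2+\mu^2v^2\big)\le\sum_pJ_\mu(\Omega_p).$$

Let $H$ be the Voronoi cell of $0$ in $\Lambda$. The function $G_\mu*\sum_{\lambda\in\Lambda}\nu_\lambda$ satisfies the Neumann condition on $\partial H$ by symmetry, so it is the maximizer for $H$. Hence
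\begin{equation}\label{JH}
J_\mu(H)=\sum_{\lambda\in\Lambda}\iint G_\mu\,d\nu_0d\nu_\lambda .
\end{equation}
We subtract $N$ times \eqref{JH} from the previous inequality, so that the self-energies cancel, and we integrate in $\mu$. This gives \eqref{attrsum} with
$$\Phi_p=\int_0^\infty\left(\frac{J_\mu(\Omega_p)}{J_\mu(H)}-1\right)d\Pi(\mu),\qquad d\Pi(\mu)=\frac{c_mJ_\mu(H)\mu^{m-1}}{m\zeta(m)I_0(\mu/4)^2}\,d\mu .$$

Split $v$ into its mean over $\Omega$ and a function of mean zero. The Poincar\'e and trace inequalities are uniform on our class of convex sets, and they give
\begin{equation}\label{area}
\frac1{\mu^2|\Omega|}\le J_\mu(\Omega)\le\frac1{\mu^2|\Omega|}+C .
\end{equation}
Moreover $(m-2)\zeta(m)$ stays between two positive constants, and $I_0$ grows exponentially. Consequently
\begin{equation}\label{mass}
\Pi((0,\infty))\le C,\qquad \Pi((0,\mu_1])\ge c\,\mu_1^{m_0}\quad\text{for }\mu_1\le1 .
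\end{equation}

\smallskip\noindent\textbf{STEP 2: Angular pieces.} Consider a piece given in polar coordinates about $p$ by $\varphi=\vartheta\sigma$, $0\le\sigma\le1$, $0\le r\le b(\sigma)$. We associate with it the number
$$j_\mu(\vartheta,b)=\sup_v\left\{2\int_0^1v(\tfrac14,\sigma)\,d\sigma-2\pi\int_0^1\!\!\int_0^{b(\sigma)}\Big(v_r^2+\frac{v_\sigma^2}{\vartheta^2r^2}+\mu^2v^2\Big)r\,dr\,d\sigma\right\}.$$
It is nondecreasing in $\vartheta$ and nonincreasing in $b$. If $\Omega$ is cut into such pieces, then
\begin{equation}\label{cut}
J_\mu(\Omega)\le\sum_i\frac{\vartheta_i}{2\pi}\,j_\mu(\vartheta_i,b_i).
\end{equation}
By symmetry, equality holds for a regular hexagon cut into its twelve right triangles.

A right triangle with angle $\vartheta$ and leg $a$ at $p$ corresponds to $b_{\vartheta,a}(\sigma)=a/\cos(\vartheta\sigma)$. Let $b_0=b_{\pi/6,1/2}$ and
$$\Psi(\vartheta,a)=\frac\vartheta{2\pi}\int_0^\infty\left(\frac{j_\mu(\vartheta,b_{\vartheta,a})}{J_\mu(H)}-1\right)d\Pi(\mu).$$
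We claim that $\Psi$ has bounded $C^2$ norm in a fixed neighbourhood of $(\pi/6,1/2)$.

Take a smooth function $\chi$, equal to $0$ for $r\le0.3$ and to $1$ for $r\ge0.45$. The change of variables $r\mapsto r+\chi(r)(b_{\vartheta,a}(\sigma)-b_0(\sigma))$ pulls the problem back to the reference triangle, without changing the linear term $l$. The quadratic term becomes a form $\mathcal Q_{\vartheta,a}$ which depends smoothly on $(\vartheta,a)$. Compare its gradient part and its mass part separately with those of $\mathcal Q_0=\mathcal Q_{\pi/6,1/2}$. We find that $\mathcal Q_{\vartheta,a}\ge\mathcal Q_0/2$, and that its first and second derivatives in $(\vartheta,a)$ are bounded by $C\mathcal Q_0$, uniformly in $\mu$. As $j_\mu=\langle l,\mathcal Q_{\vartheta,a}^{-1}l\rangle$, the first and second derivatives of $j_\mu$ are bounded by $CJ_\mu(H)$. The claim follows from \eqref{mass}.

Identity \eqref{JH} also holds for $(1+\delta)\Lambda$ and its cell when $\delta$ is small. Therefore $12\Psi(\frac\pi6,\frac{1+\delta}2)=((1+\delta)^{-m}-1)/m$, and
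\begin{equation}\label{Psi}
\Psi(\tfrac\pi6,\tfrac12)=0,\qquad \partial_a\Psi(\tfrac\pi6,\tfrac12)=-\tfrac16 .
\end{equation}

\smallskip\noindent\textbf{STEP 3: Proof of 1.} Let $\kappa=(d_p+d_p^-)^{1/2}$, so that $\kappa=O(\eta_0)$. The six angles between consecutive bonds at $p$ are at least $\pi/3-C\kappa$, and they add up to $2\pi$. So they all equal $\pi/3+O(\kappa)$. No further point of $X$ lies within $1.2$ of $p$, since it would be too close to one of the six neighbours.

For small $\eta_0$, the cell $\Omega_p$ is thus a nearly regular hexagon. It consists of twelve right triangles, two for each $q\sim p$, with legs $a_i=(1+\delta_{pq})/2$ and angles $\vartheta_i=\pi/6+O(\kappa)$. By \eqref{cut}, $\Phi_p\le\sum_i\Psi(\vartheta_i,a_i)$. In the Taylor expansion of this sum, the terms linear in $\vartheta_i-\pi/6$ cancel because $\sum_i\vartheta_i=2\pi$. By \eqref{Psi}, the sum equals $-s_p/6+O(\kappa^2)$.

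\smallskip\noindent\textbf{STEP 4: Proof of 2.} Let $K=\Omega_p\cap\overline B(p,R_\epsilon)$, where $R_\epsilon=(1-\epsilon)R$. By Lemma \ref{dissect} and scaling, $K$ consists of right triangles with hypotenuse $R_\epsilon$ and angle $\vartheta\le\pi/6$, and of sectors. We subdivide the sectors so that their angles are also at most $\pi/6$.

For a sector, $b=R_\epsilon$. For a triangle, $b(\sigma)=R_\epsilon\cos\vartheta/\cos(\vartheta\sigma)$, which is nonincreasing in $\vartheta$. So $b\ge(1-\epsilon)b_0$ for all pieces. By \eqref{cut} and the monotonicity and derivative bounds for $j_\mu$,
\begin{equation}\label{allmu}
J_\mu(\Omega_p)\le J_\mu(K)\le j_\mu\big(\tfrac\pi6,(1-\epsilon)b_0\big)\le(1+C\epsilon)J_\mu(H)\quad\text{for all }\mu>0 .
\end{equation}

The area per unit angle is $R_\epsilon^2/2$ for a sector. For a triangle it is $R_\epsilon^2\sin(2\vartheta)/(4\vartheta)$, which is strictly decreasing in $\vartheta$. Hence $|K|\ge(1-\epsilon)^2|H|$. Along any sequence with $\epsilon\to0$ and $|K|\to|H|$, twelve triangles must have angles tending to $\pi/6$, and then $d_p\to0$. Therefore $d_p>\eta^2$ implies $|K|\ge|H|+\gamma_1$ for all small $\epsilon$, with $\gamma_1=\gamma_1(\eta)>0$.

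By \eqref{area}, there are $\mu_1,\gamma_2\in(0,1)$, depending only on $\eta$, such that $J_\mu(K)\le(1-\gamma_2)J_\mu(H)$ for $\mu\le\mu_1$. With \eqref{allmu} and \eqref{mass}, we get $\Phi_p\le C\epsilon-c\gamma_2\mu_1^{m_0}$. It remains to choose $\epsilon$ small.
\end{proof}

\subsection{Proof of Proposition \ref{stab}}

\begin{proof}
By Lemma \ref{large}, we may assume $2<m\le m_0$. Below, $o(1)$ refers to $n\to\infty$, uniformly in $m$ and $X$.

Let the minimal distance $\varrho$ of $X$ be attained at $p$. By $S_p\le0$ and \eqref{mainCM} applied to $X/\varrho$,
$$\frac{\varrho^{-n}}{n\zeta(n)}\le\sum_{q\ne p}\frac{r_{pq}^{-m}}{m\zeta(m)}\le\frac{\varrho^{-m}}m .$$
Hence $\varrho\ge1-o(1)$.

Let $W(r)=r^{-n}/(n\zeta(n))$. Then $\sum_{\Lambda^*}W(\|\lambda\|)=1/n$ and $\sum_{\Lambda^*}\|\lambda\|W'(\|\lambda\|)=-1$. Both $W(1)$ and $\|W\|_*$ are $o(1)$, and $W'(1)=-1/6+o(1)$. The function $W$ is positive and convex, with $W''\ge cn$ on $(0,1+1/n]$. So for $|\delta|\le0.1$,
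\begin{equation}\label{rho}
\rho_W(\delta)\ge c_1\min(n\delta^2,|\delta|),\qquad \rho_W(\delta)\ge\frac\delta6-o(1),
\end{equation}
with $c_1>0$ absolute. By \eqref{expand} and \eqref{attrsum},
\begin{equation}\label{total}
\sum_pS_p-2eN\ge\sum_p\Big[\sum_{q\sim p}\rho_W(\delta_{pq})-\frac{s_p}6-\Phi_p\Big]-o(1)\sum_pd_p .
\end{equation}

Fix $\eta\le\eta_0$ with $c_1/\eta\ge4C_0+1$, and let $\epsilon,\gamma$ be given by Proposition \ref{attr}.2. For large $n$, we can use point 1 of that proposition when $d_p\le\eta^2$, and point 2 otherwise. A bond occurs in $d_p^-$ for at most six points $p$, so
$$\sum_{p:\,d_p\le\eta^2}d_p^-\le3\sum_p\sum_{q\sim p}\min(\delta_{pq},0)^2 .$$
We redistribute the terms $C_0d_p^-$ according to this inequality. A point with $d_p\le\eta^2$ then contributes to the first sum on the right of \eqref{total} at least
$$\sum_{q\sim p}\big(\rho_W(\delta_{pq})-4C_0\delta_{pq}^2\big)\ge d_p,$$
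by \eqref{rho}, as soon as $n\ge1/\eta$. Any other point contributes at least $\gamma-o(1)$, by \eqref{rho} and $\varrho\ge1-o(1)$. As $d_p\le6$, the right-hand side of \eqref{total} is at least $\big(\min(1,\gamma/6)-o(1)\big)\sum_pd_p$. This proves the proposition for $n_0$ large enough.
\end{proof}

\subsection{Global minimality: Proof of Theorem \ref{THM2}.B}

\begin{proof}
Let $X$ be any set of $N$ points. As long as some point has $S_p>0$, we remove it, which lowers the energy. We end with a set $X'\subset X$ to which Proposition \ref{stab} applies. Since $e<0$,
$$\En_V[X]-eN\ge|e|\,(N-\sharp X')+\frac c2\sum_{p\in X'}d_p,$$
where $d_p$ is computed in $X'$. This proves (C1).

If the left-hand side is $o(N)$, then $o(N)$ points have been removed and $\sum_pd_p=o(N)$. Fix an integer $L\geq2$ and $\epsilon\in(0,1/4)$. We have $\sum_p\mathcal D_p=o(N)$, so by \eqref{chart} all but $o(N)$ points of $X'$ are $(L,\epsilon)$-crystalline in $X'$. Only $o(N)$ points of $X'$ lie within $L+1$ of a removed point, because $X'$ has minimal distance at least $0.99$. This proves (C2).
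\end{proof}

\section{Sphere and hyperbolic plane: Proof of Theorem \ref{THM3}}

\begin{proof}
We follow Sections 2.3 and 3, with $u=\sum_{\lambda\in\Lambda_k}h_t(\lambda,\cdot)$. The heat kernel is a decreasing function of the distance. The usual Gaussian bounds for it and for its derivatives justify all the sums and limits as before.

Let $OO'$ be an edge of the tiling, $P$ its midpoint and $Q$ the center of an adjacent face, with $OPQ$ counterclockwise. The triangle $T=OPQ$ has angles $\pi/k$, $\pi/2$, $\pi/3$. Let $R$ be the length of $OQ$; on the sphere, $R<\pi/2$.

\smallskip\noindent\textbf{STEP 1: Variations of $u$.} We realize $\M$ in $\R^3$, with a bilinear form such that $\langle z,z'\rangle$ is the cosine, or the hyperbolic cosine, of the distance. The infinitesimal rotation $D_z$ extends linearly to $z\in\R^3$, and \eqref{refl} still holds. In particular, $D_zu$ is even with respect to a mirror line if $z$ is orthogonal to the plane of that line.

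Let $A=\langle O,P\rangle>0$ and $B=\langle P,Q\rangle>0$. The right angle at $P$ gives $\langle O,Q\rangle=AB$. Let $aO+bQ$ be the orthogonal projection of $P$ on the span of $O$ and $Q$. We have $a,b>0$, because the altitude from $P$ falls inside $OQ$. Taking products with $O$ and $Q$ gives $A=a+bAB$ and $B=aAB+b$, whence
\begin{equation}\label{ab}
b<1/B,\qquad a<1/A .
\end{equation}

The vectors $P-Q/B$, $P-O/A$ and $P-aO-bQ$ are orthogonal to the planes of $OP$, $PQ$ and $OQ$ respectively. So, with $g_O,g_P,g_Q$ defined as before, the functions
$$\tau_1=g_P+g_Q/B,\qquad \tau_2=g_P+g_O/A,\qquad \tau_3=g_P+ag_O+bg_Q$$
are even with respect to these three lines. On the three sides, $(\tau_1,\tau_2,\tau_3)$ equals $(g_Q/B,0,bg_Q)$, $(0,g_O/A,ag_O)$ and $(g_P,g_P,g_P)$ respectively. By \eqref{ab}, a negative minimum on a side is again attained by the even function.

Step 1 of Lemma \ref{mono} remains valid, since on $T$ the field $D_Q$ increases the distance to $O$ and $D_P$ decreases it. Hence Lemma \ref{mono} holds. So does Corollary \ref{signs}, where now $\sigma O=2AP-O$ and $g_O\circ\sigma=g_O+2Ag_P$.

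\smallskip\noindent\textbf{STEP 2: Folding.} By the law of cosines, two points at distances $r_1,r_2\le R$ from $z$, not both equal to $R$, and seen from $z$ under an angle at most $2\pi/3$, are at distance less than $\ell_k$. Hence Lemma \ref{dissect} holds, with $\vartheta\le\pi/k$.

The angle $\beta$ at $Q$ of the right triangle $OFQ$ satisfies $\cot\vartheta\cot\beta=\langle O,Q\rangle$, and $\beta=\pi/3$ when $\vartheta=\pi/k$. So $\beta\in[\pi/3,\pi/2)$, and \eqref{legs} holds. In the computation on sectors, $r^{-2}$ is replaced by $\sin^{-2}r$ or $\sinh^{-2}r$.

The rest of Section \ref{fold}, with $z=p$, is unchanged. As $\xi(p)=O$, inequality \eqref{max} is not needed. We obtain $u_X(t,p)\le u(t,O)$, with equality only if $X$ is a copy of $\Lambda_k$.
\end{proof}

\end{document}
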